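\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{$L^p$ estimates for the Hilbert transform along a vector field
in $\R^3$ depending on one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Hilbert transform along any measurable vector field in
$\R^3$ that depends only on the first coordinate is bounded on $L^p$ for
$2\le p<p_0$, where $p_0>2$ is an absolute constant. On a single frequency
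annulus we obtain the range $3/2<p<\infty$. The proof combines a stopping time
for popular lines of slopes with a maximal theorem for the planar ellipses that
it produces.
\end{abstract}

\section{Introduction}

We prove $L^p$ estimates beyond $p=2$ for the Hilbert transform along a
measurable one-variable vector field in three dimensions. In the plane such
estimates are due to Bateman and Thiele \cite{BT}. In $\R^3$, to our knowledge,
only $p=2$ was known, even for functions with frequencies in one annulus.

\subsection{Hilbert transforms along lines in space}

Write points of $\R^3$ as $(x,y)\in\R\times\R^2$, with dual variables
$(\xi,\eta)$. For a slope $v\in\R^2$ let
\[
H_vf(x,y)=\frac i\pi\,\mathrm{p.v.}\!\int f(x-t,y-tv)\,\frac{dt}t .
\]
This is the multiplier with symbol $\sgn(\xi+\eta\cdot v)$. Given a measurable
$u\colon\R\to\R^2$, the Hilbert transform along the field $(1,u(x))$ is
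\[
Hf(x,y)=H_{u(x)}f(x,y).
\]

\begin{thm}\label{main}
There is an absolute constant $p_0>2$ such that for $2\le p<p_0$, every
measurable $u\colon\R\to\R^2$, and every Schwartz function $f$,
\[
\|Hf\|_{L^p(\R^3)}\le C_p\|f\|_{L^p(\R^3)} .
\]
\end{thm}

For $\tau\in2^{\mathbb Z}$ let $P_\tau$ be the usual smooth Littlewood--Paley
multipliers in $y$, supported in $1/2\le\tau|\eta|\le2$, with $\sum P_\tau^2=1$.

\begin{thm}\label{annulus}
For $3/2<p<\infty$ we have $\|HP_\tau f\|_p\le C_p\|f\|_p$, uniformly in $u$
and $\tau$.
\end{thm}

These operators are a test case for Stein's conjecture on Hilbert transforms
along Lipschitz vector fields. Indeed, by scaling and approximation, a uniform
$L^p$ bound for truncated transforms along Lipschitz fields would give the same
bound for $H$. The case $p=2$ of Theorem \ref{main} follows from the theorems of
Plancherel and Carleson, an observation attributed to Coifman and El Kohen (see
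\cite{BT}). In the plane, single annulus estimates were proved by Lacey and Li
\cite{LL} and Bateman \cite{B2}, and the full one-variable operator was bounded
for $3/2<p<\infty$ in \cite{BT}. The planar Lipschitz problem has now been solved
for $p=2$ in \cite{O} and for $2\le p<\infty$ by Long \cite{Lo}. The higher
dimensional results of \cite{BDPR,Fl,Lo} concern fields of hyperplanes. See
\cite{DP} for a survey.

Lines in $\R^3$ have codimension two, and this causes a new difficulty. A
frequency $(\xi,\eta)$ is singular for a whole line of slopes. When $u$
concentrates near that line, a single annulus contains a copy of the full planar
operator, with a Littlewood--Paley decomposition of its own. The associated
tubes have thin elliptical cross sections whose directions change from one
annulus to the next. To sum over annuli we must show that these ellipses do not
form a Besicovitch configuration. This is the purpose of Lemma \ref{maximal}.

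The reduction to Proposition \ref{local} follows \cite{BT}. The selection of
popular slopes, and the stopping time on their accumulated density, are adapted
from Bateman \cite{B1,B3}. We partition the plane of slopes by the method of
Willard \cite{W}; for other uses of partitioning in this subject see \cite{DP}.
Lemma \ref{maximal} is proved by a $TT^*$ argument of the type used in
\cite{ASV,BO}, and Lemma \ref{cover} by a selection in the style of C\'ordoba and
Fefferman \cite{CF}.

We expect Theorem \ref{main} to hold for all $1<p<\infty$, but we do not prove
this, and the value of $p_0$ given by the argument is close to $2$. We also leave
open higher dimensions and the corresponding maximal function.

\section{Outline of proof}

Every measurable $u$ is a pointwise limit of functions
$u_n(x)+n^{-1}(\cos x,\sin x)$ with $u_n$ simple. By Fatou's lemma we may
therefore assume that $u$ is bounded and that the preimage of every line is a
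null set.

Put $[f]_p(x)=\|f(x,\cdot)\|_{L^p(\R^2)}$ and $[f]=[f]_2$. Let $S_\omega$ be the
Fourier projection in $x$ onto an interval $\omega$. We use two forms of the
Carleson--Hunt theorem. The first is that $\sup_\omega|S_\omega\cdot|$ is bounded
on $L^q(\R;L^2)$ for $1<q<\infty$ \cite{RRT}. By Plancherel's theorem in $y$, it
gives
\begin{equation}\label{CH}
\|\cC f\|_q\lesssim_q\|[f]\|_q,\qquad\text{where }\ \cC f=\sup_v\,[H_vf].
\end{equation}
The second is the variational estimate of \cite{OSTTW},
\begin{equation}\label{var}
\int_\R\sup\sum_i|S_{\omega_i}h|^3\lesssim\int_\R|h|^3,
\end{equation}
where the supremum is over families of disjoint intervals.

We will also use the formula
$H_vf(x,y+xv)=\frac i\pi\int f(s,y+sv)\frac{ds}{x-s}$. It shows that if $f$
vanishes on $3J\times\R^2$ and $x,x'\in J$, then
\begin{equation}\label{reg}
\bigl|[H_vf]_p(x)-[H_vf]_p(x')\bigr|\lesssim\inf_JM[f]_p ,
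\end{equation}
with $M$ the Hardy--Littlewood maximal operator on $\R$.

Our main task is to find one exceptional set that works for all annuli.

\begin{prop}\label{local}
There is an absolute constant $A>0$ with the following property. Given
$0<\epsilon\le1$, $\tau_0>0$, and a bounded measurable $G\subset\R^3$, there is
$\Omega\subset\R^3$ with $|\Omega|\lesssim\epsilon^{-A}|G|$ such that
\[
\|\one_GHP_\tau\one_{\Omega^c}\|_{2\to2}\lesssim\epsilon
\qquad\text{for all }\tau\ge\tau_0 .
\]
\end{prop}

To deduce Theorem \ref{main}, suppose that
$\sum_{\tau\ge\tau_0}|f_\tau|^2\le\one_{F_0}$. Splitting each $f_\tau$ according
to $\Omega$ and using the $L^2$ bound for $H$, we get
\[
\int_G\sum_\tau|HP_\tau f_\tau|^2\lesssim
\inf_{0<\epsilon\le1}\min\bigl(|F_0|,\ \epsilon^2|F_0|+\epsilon^{-A}|G|\bigr)
\lesssim|F_0|^{\frac A{A+2}}|G|^{\frac2{A+2}} .
\]
This is a restricted weak type estimate for $\ell^2$-valued functions at
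$p_0=2+4/A$. By interpolation, $(f_\tau)\mapsto(HP_\tau f_\tau)$ is bounded on
$L^p(\ell^2)$ for $2\le p<p_0$, uniformly in $\tau_0$. Take $f_\tau=P_\tau f$.
Since $H$ commutes with $P_\tau$, the Littlewood--Paley inequality in $y$ gives
Theorem \ref{main}.

The next lemma lets us prove $L^2$ bounds on one interval at a time, where small
sets of $x$ can be discarded.

\begin{lemma}\label{global}
Let $T=aHb$, where $a(x)$ and $b(x)$ are measurable families of contractions on
$L^2(\R^2)$. Suppose that $\sigma\le1$ and that
\[
\int_I[T(\one_{3I}f)]\lesssim\sigma|I|^{1/2}\|\one_{3I}f\|_2
\]
for all dyadic intervals $I$ and all $f$. Then $\|T\|_{2\to2}\lesssim\sigma^c$.
The same holds for the ordinary Hilbert transform, with scalar $a$ and $b$.
\end{lemma}

\subsection{Agenda}
Section \ref{ingredients} states the remaining lemmas and derives Proposition
\ref{local} from them. The lemmas are proved in Sections \ref{stopproof},
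\ref{maxproof}, and \ref{restproof}. Theorem \ref{annulus} is proved in Section
\ref{annproof}.

\subsection{Notation}
The letters $C$ and $c$ denote positive constants that may change from line to
line. They, and the constants implicit in $\lesssim$ and $\sim$, depend at most
on Lebesgue exponents. For an operator, $\|T\|$ is its norm on $L^2$. We write
$\av h_I$ for the average of $h$ on $I$, and $G_x=\{y:(x,y)\in G\}$. For nonzero
$w,w'\in\R^2$, $d(w,w')$ is the absolute value of the sine of the angle between
them. This is a metric on unoriented directions.

\section{The main ingredients}\label{ingredients}

\subsection{Statements}

The first lemma divides an interval into sets $E$ on which $u$ stays near a
line. On such a set, all scales of $H$ above a certain length can be replaced by
one average, followed by a multiplier in $y$.

\begin{lemma}\label{stop}
Let $I_0$ be a dyadic interval, $X\subset I_0$, and $\Sigma\supset u(X)$ a
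rectangle. Let $\Xi\subset\R^2\setminus\{0\}$ be compact and $0<\kappa<1/2$.
There are a partition of almost all of $X$ into sets $E$, dyadic intervals $I_E$
with $E\subset I_E\subset I_0$, a collection $\cJ\ni I_0$ of dyadic subintervals
of $I_0$, and for each $J\in\cJ$ a partition of $\Sigma$ into $O(\kappa^{-20})$
triangles, with the properties below.

For $x\in E$ put $r(x)=|I_E|$. If $I_E\ne I_0$, let $J(x)$ be the smallest
member of $\cJ$ strictly containing $I_E$, let $\Delta(x)$ be the triangle of
$J(x)$ containing $u(x)$, and let $\Delta_x=\kappa r(x)(\Delta(x)-u(x))$.
\begin{enumerate}
\item $|E|\ge\kappa^{30}|I_E|$, and for some $\xi\in\R$ and $\eta\in\Xi$ we have
$|\xi+\eta\cdot u|\le1/|I_E|$ on $E$.
\item For dyadic $J\subset I_0$, $\eta\in\Xi$, $A\ge1$, and any interval
$\omega$,
\[
|\{x\in X\cap J: r(x)<|J|,\ r(x)|\omega|\le A,\ \eta\cdot u(x)\in\omega\}|
\lesssim A\kappa^{30}|J| .
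\]
\item $\sum_{J\in\cJ}|J|\lesssim\kappa^{-2}|I_0|$.
\item Let $m_x$ be multipliers in $y$ with jointly measurable symbols bounded by
$1$. Suppose that for $\eta\in\Xi$,
\begin{equation}\label{sign}
m_x(\eta)=\pm1\ \text{ if }\ \pm\eta\cdot\Delta_x\subset[-1,\infty)
\ \text{ and }\ |\eta\cdot\Delta_x|\ge20 .
\end{equation}
If $f$ is supported in $3I_0\times\R^2$ and has $y$-frequencies in $\Xi$, then
\[
\one_XHf=\sum_E\one_E(U_E+m_xV_E)(\one_{3I_E}f)+\mathcal Rf,
\]
where $\|[\mathcal Rf]\|_q\lesssim\kappa^c\|[f]\|_q$ for $1<q<\infty$. Each of
$U_E,V_E$ has the form $\int e^{isx}He^{-isx}\,d\varpi(s)$, for a measure
$\varpi$ of total variation $O(1)$, and $V_E=0$ if $I_E=I_0$.
\end{enumerate}
\end{lemma}

In particular, $\|aU_Eb\|+\|aV_Eb\|\lesssim\|aHb\|$ for $a,b$ as in Lemma
\ref{global}. Also, part 1 and Kolmogorov's inequality give
\begin{equation}\label{sum}
\sum_E|I_E|^{1/2}\|\one_{3I_E}f\|_2\lesssim
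\kappa^{-30}\int_{I_0}\bigl(M([f]^2)\bigr)^{1/2}
\lesssim\kappa^{-30}|I_0|^{1/2}\|f\|_2 .
\end{equation}

A \emph{plate} $K=(\lambda,\tau,e)$ is the centered ellipse in $\R^2$ with
semi-axes $\lambda\ge\tau$ along the unit vectors $e$ and $e^\perp$. We call
$\tau$ its width. Let $|\cdot|_K$ be the norm with unit ball $K$, and let
$\chi_K$ be the multiple of $(1+|y|_K)^{-4}$ with integral $1$. The density of a
set $G$ at scale $K$ is
\[
\rho_K^G(x,y)=\chi_K*\one_{G_x}(y).
\]
A multiplier $S$ in $y$ is \emph{adapted} to $K$ if, after the linear change of
variables taking $K$ to the unit disc, its kernel obeys uniform Schwartz bounds.
For $\rho=\rho_K^G(x,\cdot)$, adapted $S$, and $|\alpha|\le1$, we have
\begin{equation}\label{slow}
\rho(y+w)\le(1+|w|_K)^4\rho(y),\qquad
|S(\rho^\alpha g)|\lesssim\rho^\alpha\,(\chi_K*|g|).
\end{equation}

Given $e$ and powers of two $\tau\le\Lambda$, write $K_\lambda=(\lambda,\tau,e)$
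for the powers of two $\lambda\in[\tau,\Lambda]$. Choose real even multipliers
$Q_\lambda$ adapted to $K_\lambda$, with $\sum Q_\lambda^3=1$ on
$|\eta|\le4/\tau$. We take them supported where $\tau|\eta|\le8$ and
$\lambda|\eta\cdot e|\le8$, and also where $\lambda|\eta\cdot e|\ge2$ if
$\lambda<\Lambda$.

\begin{lemma}\label{LP}
Let $T$ be a bounded operator on $L^2(\R^3)$ that commutes with translations in
$y$ and annihilates the frequencies $|\eta|>4/\tau$. For all sets $F,G$,
\[
\|\one_GT\one_F\|\lesssim\max_\lambda
\|(\rho^G_{K_\lambda})^{1/4}\,TQ_\lambda\,(\rho^F_{K_\lambda})^{1/4}\| .
\]
The same holds on a single slice $\R^2$.
\end{lemma}

Next we describe the plates that may be used at a point $x$. For a dyadic
interval $J\ni x$, let $\nu_J^x$ be the distribution of $u(x')-u(x)$ when $x'$ is
uniform in $J$. Fix a small $\beta>0$. A \emph{flag} at $x$ is a quadruple
$(I,e,\tau,\Lambda)$, with $I\ni x$ dyadic, $e$ a unit vector, and
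$0<\tau\le\Lambda$. To it we attach
\begin{gather*}
Y=\{w:|w\cdot e^\perp|\le\tau/|I|+\tau|w|/\Lambda\},\\
D=\inf\bigl\{s\ge0:\nu_I^x\{|w|\le s/|I|\}>\beta\bigr\},\\
Z_n=\{w:|w|\ge4D/|I|,\ |w\cdot e^\perp|\ge4\tau/|I|,\
2^{-n-1}\le d(w,e)\le2^{-n+2}\}.
\end{gather*}
Let $B$ be the set of integers $n$ such that $\nu_J^x(Z_n)\ge\beta$ for some
dyadic $J$ with $x\in J\subset I$.

\begin{defn}
The flag is \emph{good} if
\begin{enumerate}
\item[(a)] $\nu_J^x(Y)\ge2\beta$ for every dyadic $J$ with $x\in J\subset I$;
\item[(b)] $\nu_I^x\{w\in Y:|w|\ge\Lambda/|I|\}\ge\beta$;
\item[(c)] $\#B\le\beta^{-3}$.
\end{enumerate}
We let $\cK(x)$ be the set of plates $K$ with $K\subset K'\subset\beta^{-1}K$,
where $K'$ is either a disc or a plate $(\lambda,\tau,e)$,
$\tau\le\lambda\le\Lambda$, from a good flag at $x$.
\end{defn}

Conditions (a) and (b) say that the direction $e$ can be read off from the
values of $u$. Condition (c) says that directions read off at smaller scales make
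only a few dyadic angles with $e$. For measurability, we allow only rational
lengths and the countably many directions that occur in Section \ref{propproof}.

\begin{lemma}\label{typical}
Fix $I$, $\tau$, and a line $\Pi$ parallel to $e$. The set of $x\in I$ with
$\dist(u(x),\Pi)\le\tau/|I|$ at which (c) fails has measure $O(\beta|I|)$.
\end{lemma}

\begin{lemma}\label{maximal}
For every $x$ and every $g\in L^2(\R^2)$,
\[
\Bigl\|\sup_{K\in\cK(x)}\chi_K*|g|\Bigr\|_2\lesssim\beta^{-8}\|g\|_2 .
\]
\end{lemma}

The last ingredient passes from slices to tubes.

\begin{lemma}\label{cover}
Let $G\subset\R^3$ have finite measure and bounded projection on the $x$-axis,
and let $\gamma,\tau_0>0$. There is a set $\Omega$ with
$|\Omega|\lesssim\gamma^{-3}|G|$ and the following property. Let $I$ be dyadic,
$K$ a plate of width at least $\tau_0$, and $\ell(x)=y_0+x\theta$. Suppose that
\[
|I|(u(x)-\theta)\in K\quad\text{and}\quad\ell(x)+3K\subset G_x
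\]
for all $x$ in a set $E\subset I$ with $|E|\ge\gamma|I|$. Then the tube
$R=\{(x,y):x\in3I,\ y\in\ell(x)+K\}$ satisfies $|R\setminus\Omega|\le\gamma|R|$.
\end{lemma}

\subsection{Defining the set $\Omega$}

Let $G$ and $\tau_0$ be as in Proposition \ref{local}. Let $\kappa$ be a small
power of two, $\beta=\kappa^{60}$, and $\gamma=\kappa^{C_0}$, with $C_0$ a large
absolute constant. Put
\[
G_1=\Bigl\{(x,y):\sup_{K\in\cK(x)}\rho_K^G(x,y)>\gamma\Bigr\},
\]
and define $G_2$ from $G_1$ in the same way. Let $\Omega$ be given by Lemma
\ref{cover} for $G_2$, and put $F=\Omega^c$. By Lemma \ref{maximal},
$|\Omega|\lesssim\kappa^{-C}|G|$. It therefore suffices to prove
\begin{equation}\label{goal}
\|\one_GHP_\tau\one_F\|\lesssim\kappa^c,\qquad\tau\ge\tau_0 .
\end{equation}

Since $\cK(x)$ contains the discs, $G\subset G_1$ up to a null set. By
\eqref{slow}, for $K\in\cK(x)$,
\begin{equation}\label{fill}
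\rho_K^G(x,y)\ge\gamma^{1/2}\quad\Longrightarrow\quad
y+\gamma^{-1/10}K\subset(G_1)_x ,
\end{equation}
and likewise for the pair $G_1,G_2$. The mass of $\chi_K$ outside $tK$ is
$O(t^{-2})$, so
\begin{equation}\label{apart}
\rho_K^G(x,y)\,\rho_K^{G_1^c}(x,y)\lesssim\gamma^{1/5},\qquad K\in\cK(x).
\end{equation}

\subsection{Slopes near a point or a line}

\begin{claim}\label{point}
Let $S$ be adapted to a plate $K$ of width at least $\tau_0$, let $I$ be dyadic,
and let $\theta\in\R^2$. Suppose that $K\in\cK(x)$ and $|I|(u(x)-\theta)\in100K$
for all $x$ in a set $E\subset I$. Then
\[
\|\one_E\,(\rho_K^{G_1})^{1/4}\,HS\,(\rho_K^F)^{1/4}\,\one_{3I}\|\lesssim\gamma^c .
\]
\end{claim}

\begin{proof}
Fix a line $\ell(x)=y_0+x\theta$, and put
\[
a(x)=\one_E(x)\rho_K^{G_1}(x,\ell(x)),\qquad b(x)=\one_{3I}(x)\rho_K^F(x,\ell(x)).
\]
We first show that $\av a_J\av b_{3J}\lesssim\gamma^{1/5}$ for every dyadic $J$.
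We may assume $J\subset I$ and $\av a_J\ge2\gamma^{1/2}$. Then $a\ge\gamma^{1/2}$
on a subset of $J$ of measure at least $\gamma|J|$. By \eqref{fill}, Lemma
\ref{cover} applies to the tube over $3J$ around $\ell$ with cross section
$\frac13\gamma^{-1/10}K$. Hence
$\av b_{3J}\lesssim\gamma\cdot\gamma^{-1/5}+\gamma^{1/5}$, as required.

If $\mathcal H$ is the ordinary Hilbert transform, it follows that
\[
\int_Ja^{1/4}|\mathcal H(b^{1/4}\one_{3J}h)|
\lesssim\|a^{1/4}\one_J\|_4\,\|b^{1/4}\one_{3J}h\|_{4/3}
\lesssim\gamma^{1/20}|J|^{1/2}\|\one_{3J}h\|_2 .
\]
By Lemma \ref{global}, $\|a^{1/4}\mathcal Hb^{1/4}\|\lesssim\gamma^c$. By
H\"older's inequality, the operator $h\mapsto a^{1/4}\av{b^{1/4}h}_{3I}$ obeys
the same bound.

Use \eqref{slow} to move the weight past $S$, and integrate in $y_0$. The first
bound then proves the claim with $H_\theta$ in place of $H$. For $x\in E$ and
$x'\in3I$, the mean value theorem bounds the kernel of $(H-H_\theta)S$ by
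\[
C|I|^{-1}|K|^{-1}(1+|y-y'-(x-x')\theta|_K)^{-10}.
\]
So the second bound handles the difference in the same way.
\end{proof}

\begin{claim}\label{line}
Let $I$ be dyadic, and let $\Lambda\ge\tau$ be powers of two with
$\tau\ge\tau_0$. Suppose that $X\subset I$, and that $u(X)$ lies in a rectangle
$\Sigma$ with sides $16\Lambda/|I|$ along $e$ and $4\tau/|I|$ along $e^\perp$.
Suppose also that $K_\lambda\in\cK(x)$ for $x\in X$ and
$\tau\le\lambda\le\Lambda$. Then
\[
\|\one_X\one_{G_1}HP_\tau\one_F\one_{3I}\|\lesssim\gamma^c .
\]
\end{claim}

\begin{proof}
By Lemma \ref{LP} it is enough to bound each operator
\[
T_\lambda=\one_X(\rho_{K_\lambda}^{G_1})^{1/4}HP_\tau Q_\lambda
(\rho_{K_\lambda}^F)^{1/4}\one_{3I}.
\]
For $\lambda=\Lambda$ this is Claim \ref{point}. For $\lambda<\Lambda$ we verify
the hypothesis of Lemma \ref{global}, and only intervals $I_0\subset I$ need to
be considered. Apply Lemma \ref{stop} to $X\cap I_0$ and $\Sigma$, with a new
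parameter $\kappa'$ and with
\[
\Xi=\{\eta:\tau|\eta|\le2,\ 2\le\lambda|\eta\cdot e|\le8\}.
\]
By part 1, $u\cdot e$ varies by at most $5\lambda/|I_E|$ on each $E$. Thus Claim
\ref{point} applies to $E$, $I_E$, and $K_\lambda$.

Let $\varsigma(x)$ be the sign of $w\cdot e$ at a point $w\in\Delta_x$ where
$|w\cdot e|$ is largest. For $\eta\in\Xi$ and $w\in\Delta_x$, the numbers
$\eta\cdot w$ and $(\eta\cdot e)(w\cdot e)$ differ by at most $8\kappa'\le4$. So
if $\eta\cdot\Delta_x\subset[-1,\infty)$ has length at least $20$, then
$(\eta\cdot e)(w\cdot e)$ is at least $-5$ on $\Delta_x$ and reaches $15$.
Therefore $m_x(\eta)=\varsigma(x)\sgn(\eta\cdot e)$ satisfies \eqref{sign}.

Both $P_\tau Q_\lambda$ and $\sgn(\eta\cdot e)P_\tau Q_\lambda$ are adapted to
$K_\lambda$. Part 4, Claim \ref{point}, and \eqref{sum} now give
\[
\int_{I_0}[T_\lambda(\one_{3I_0}f)]\lesssim
(\kappa'^{\,c}+\kappa'^{\,-30}\gamma^c)\,|I_0|^{1/2}\|\one_{3I_0}f\|_2 .
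\]
Take $\kappa'$ to be a small power of $\gamma$.
\end{proof}

\subsection{Proof of estimate \eqref{goal}}\label{propproof}

Fix $\tau\ge\tau_0$ and a dyadic interval $I_0$. Apply Lemma \ref{stop} with
$X=I_0$, a square $\Sigma$ containing the range of $u$, and
$\Xi=\{1/2\le\tau|\eta|\le2\}$. Each $u(E)$ lies within $2\tau/|I_E|$ of a line
$\Pi_E$. Let $\tilde P_\tau$ be a smooth cutoff equal to $1$ on $\Xi$ and
supported in $\tau|\eta|\le4$.

\begin{claim}\label{groups}
After removing a set of measure $O(\kappa|I_0|)$ from $I_0$, each $E$ is a union
of at most $1/\kappa$ sets $X$ satisfying the hypotheses of Claim \ref{line} with
$I=I_E$.
\end{claim}

\begin{proof}
Let $e$ be the direction of $\Pi_E$. Order $E$ by the value of $u\cdot e$, cut it
into $1/\kappa$ consecutive groups of equal measure, and discard the first and
last. Suppose that a remaining group $X$ lies between two cuts at distance
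$s/|I|$. If $s<16\tau$, take $\Lambda=\tau$; the only plate is then a disc.

Otherwise take a power of two $\Lambda\in(s/16,s/8]$, and consider the flag
$(I,e,4\tau,4\Lambda)$ at $x\in X$. We have $u(E)-u(x)\subset Y$. One of the two
neighboring groups has all its slopes at distance at least $s/(2|I|)$ from
$u(x)$. Since $\kappa^{31}\ge\beta$, this gives (b). Condition (a) holds unless
$x$ lies in a dyadic $J\subset I$ with $|E\cap J|<2\beta|J|$. Passing to maximal
such $J$, we see that these points of $E$ have measure at most $2\beta|I|$.
Condition (c) does not involve $\Lambda$, and holds outside a subset of $E$ of
measure $O(\beta|I|)$ by Lemma \ref{typical}.

At the remaining points the flag is good, so $K_\lambda\in\cK(x)$, with
$K'=4K_\lambda$. The total measure discarded is
$O(\kappa+\beta\kappa^{-30})|I_0|$.
\end{proof}

Fix a smooth odd nondecreasing function $\psi$ with $\psi=1$ on $[1,\infty)$.

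\begin{claim}\label{mult}
There are vectors $z(x)$ such that $m_x(\eta)=\psi(\eta\cdot z(x))$ satisfies
\eqref{sign}, and such that outside a set of $x$ of measure $O(\kappa|I_0|)$,
\[
\|\one_{G_x}\,m_x\tilde P_\tau\,\one_{(G_1)_x^c}\|\lesssim\gamma^{1/20}.
\]
\end{claim}

\begin{proof}
If $I_E=I_0$, take $z=0$. In the other cases write $r=r(x)$. The width of a
convex set will mean the least width of a strip containing it. We note that
$\sum|J|\lesssim\kappa^{-22}|I_0|$, where the sum is over all pairs $(J,\Delta)$
with $J\in\cJ$ and $\Delta$ a triangle of $J$.

\emph{Choice of $z$.} If $\Delta_x$ has width at most $12\tau$, let $z$ be its
centroid and discard $x$. For each pair $(J,\Delta)$, apply part 2 of Lemma
\ref{stop} with $\omega=\eta\cdot\Delta$, where $\eta$ has length $1/\tau$ and is
normal to the narrowest strip. It shows that we discard measure
$O(\kappa^{29}|J|)$.

Otherwise, choose $\Lambda_0\ge6\tau$ so that
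$\Delta_x'=\Delta_x\cap\{|w|\le\Lambda_0\}$ has width exactly $12\tau$, and let
$z$ be the centroid of $\Delta_x'$. Then $|\eta\cdot\Delta_x'|\ge6$ for
$\eta\in\Xi$. The centroid of a planar convex body projects into the middle third
of every projection of the body. So \eqref{sign} holds in both cases.

\emph{Choice of plates.} Let $\Lambda$ be the power of two with
$\Lambda\le\Lambda_0<2\Lambda$. We will find, for most $x$, a direction $e$ with
\begin{equation}\label{zplate}
|z\cdot e^\perp|\le48\tau,\qquad K_\lambda\in\cK(x)\ \text{ for }\
\tau\le\lambda\le\Lambda .
\end{equation}
If $\Lambda_0<48\tau$ any $e$ will do, since the plates are comparable to discs.
So assume $\Lambda_0\ge48\tau$.

Let $h_i$ be the greatest distance from a point $w_i\in\Delta_x'$ to the line
through the $i$th side of $\Delta_x$. The disc with center $(w_1+w_2+w_3)/4$ and
radius $\min(h_1,h_2,h_3,\Lambda_0)/4$ lies in $\Delta_x'$. Hence $h_i\le24\tau$
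for some $i$. Let $e$ be the direction of that side. Then
$|w\cdot e^\perp|\le24\tau$ on $\Delta_x'$, and by convexity
$|w\cdot e^\perp|\le24\tau(1+|w|/\Lambda)$ on $\Delta_x$.

Let $I$ be the dyadic parent of $I_E$, and consider the flag
\[
(I,\ e,\ 48\tau/\kappa,\ 2\Lambda/\kappa).
\]
We have just shown that $\Delta(x)-u(x)\subset Y$. If the flag is good then
\eqref{zplate} follows, since $48/\kappa\le1/\beta$. We check the three
conditions.

For (a), discard $x$ if it lies in a dyadic subinterval of $J=J(x)$ in which
$u^{-1}(\Delta)$ has density less than $2\beta$, where $\Delta=\Delta(x)$. This
costs at most $2\beta|J|$ for each pair $(J,\Delta)$.

For (b), put $X(J')=\{x'\in J':r(x')<|J'|,\ u(x')\in\Delta\}$. Discard $x$ if
$|X(I)|<\kappa^{25}|I|$. Such an $x$ belongs to $X(J')$ for a maximal dyadic
$J'\subset J$ with $|X(J')|<\kappa^{25}|J'|$. So this costs at most
$\kappa^{25}|J|$ for each pair. Now consider the points $x'\in X(I)$ with
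$|u(x')-u(x)|<\Lambda/(\kappa r)$. Their slopes lie in a strip of width
$24\tau/(\kappa r)$, so by part 2 they have measure $O(\kappa^{29}|I|)$. The rest
of $X(I)$ gives (b).

For (c), note that $u(x)$ is within $48\tau/(\kappa|I|)$ of the line through the
chosen side of $\Delta(x)$. Apply Lemma \ref{typical} for each $E$ and each of the
$O(\kappa^{-20})$ possible lines. This costs $O(\beta\kappa^{-50}|I_0|)$ in all.
The total measure discarded is $O(\kappa^3|I_0|)$.

\emph{Conclusion.} If $|z\cdot e|\le C\lambda$, then $z\in C'K_\lambda$ by
\eqref{zplate}. If $|z\cdot e|>C\lambda$ with $C$ large, then $\lambda<\Lambda$,
and $m_x(\eta)=\sgn(z\cdot e)\sgn(\eta\cdot e)$ on the support of $Q_\lambda$. In
either case $m_x\tilde P_\tau Q_\lambda$ is adapted to $K_\lambda$. The claim
follows from Lemma \ref{LP}, \eqref{slow}, and \eqref{apart}.
\end{proof}

Now let $f$ be supported in $3I_0\times\R^2$, and apply part 4 of Lemma
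\ref{stop} to $P_\tau\one_Ff$. On functions with frequencies in $\Xi$,
\[
\one_Gm_xV_E=\one_Gm_x\tilde P_\tau\one_{G_1}V_E
+\one_Gm_x\tilde P_\tau\one_{G_1^c}V_E .
\]
Off the discarded sets, the first term and the term $\one_GU_E$ are controlled by
Claims \ref{line} and \ref{groups}. The second term is controlled by Claim
\ref{mult}. On the discarded sets we use Cauchy--Schwarz and the $L^2$ bound for
$H$. Summing by \eqref{sum}, we obtain
\[
\int_{I_0}[\one_GHP_\tau\one_Ff]\lesssim
(\kappa^{1/2}+\kappa^c+\kappa^{-31}\gamma^c)\,|I_0|^{1/2}\|f\|_2 .
\]
Choose $C_0$ so large that $\kappa^{-31}\gamma^c\le\kappa$. Lemma \ref{global}
gives \eqref{goal}, and hence Proposition \ref{local}.

\section{Proof of the stopping time Lemma \ref{stop}}\label{stopproof}

We begin with a consequence of \eqref{var}.

\begin{claim}\label{tent}
Let $A\ge1$. For $x$ in a set $X'\subset\R$, let $\omega(x)$ be a closed interval
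of length $A/r(x)$, where $r$ is bounded and takes values in $2^{\mathbb Z}$.
Suppose that
\begin{equation}\label{tentcond}
|\{x\in X'\cap L:r(x)\le|L|,\ \xi\in\omega(x)\}|\le\sigma|L|
\end{equation}
for all dyadic $L$ and all $\xi$. Then
$Th(x)=\one_{X'}(x)\sup_{\omega\subset\omega(x)}|S_\omega h(x)|$ satisfies
$\|Th\|_2\lesssim(A\sigma)^{1/6}\|h\|_2$.
\end{claim}

\begin{proof}
Suppose $|S_\omega h(x)|>t$ with $\omega\subset\omega(x)$, and write $r=r(x)$.
Since $|\omega|\le A/r$,
\[
t^3\lesssim\frac Ar\int|S_\omega h(x')|^3(1+|x-x'|/r)^{-4}\,dx' .
\]
So for some $n\ge0$ the integral of $|S_\omega h|^3$ over $[x-2^nr,x+2^nr]$ is at
least $cA^{-1}2^{3n}rt^3$. Fix $n$ and consider the corresponding rectangles
$[x-2^nr,x+2^nr]\times\omega(x)$. Select a disjoint subfamily greedily, in order
of decreasing $r$. By \eqref{var}, the selected values $r_i$ satisfy
$\sum r_i\lesssim A2^{-3n}t^{-3}\|h\|_3^3$.

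The rectangle of each $x$ meets a selected one with $r_i\ge r(x)$. Then
$|x-x_i|\le2^{n+1}r_i$, and $\omega(x)$ contains an endpoint of $\omega(x_i)$. By
\eqref{tentcond}, these $x$ have measure $O(\sigma2^nr_i)$. Summing in $i$ and
$n$ gives $|\{Th>t\}|\lesssim A\sigma t^{-3}\|h\|_3^3$. Interpolate with the
Carleson--Hunt theorem on $L^{3/2}$.
\end{proof}

We now construct the sets $E$. Run through the dyadic $I\subset I_0$ in order of
decreasing length. For $\xi\in\R$ and $\eta\in\Xi$, consider the points of
$X\cap I$ not yet selected at which $|\xi+\eta\cdot u|\le1/|I|$. As long as one
of these sets has measure at least $\kappa^{30}|I|$, select it as a set $E$ and
put $I_E=I$. Since $u$ and $\Xi$ are bounded, the points never selected have
density less than $\kappa^{30}$ in all small dyadic intervals. So they form a
null set. This proves part 1.

For part 2, let $l$ be the largest power of two with $l\le|J|$ and
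$l|\omega|\le2A$. The points in question have $r(x)<l$, so they are still
unselected after the intervals of length $l$ have been treated. Since $\omega$ is
covered by $O(A)$ intervals of length $2/l$, part 2 follows.

To define $\cJ$, let
\[
\Theta(I)=\sum_{E:\,I_E\supset I}\frac{|E|}{|I_E|}.
\]
Put $I_0$ in $\cJ$. Whenever $J\in\cJ$, add the maximal dyadic $J'\subsetneq J$
with $\Theta(J')>\Theta(J)+\kappa^2$. For each dyadic $L\subset I_0$,
\[
\sum_{J\in\cJ,\,J\subset L}\one_J\le
\one_L+\kappa^{-2}\sum_{E:\,I_E\subset L}\frac{|E|}{|I_E|}\one_{I_E}.
\]
Since the sets $E$ are disjoint, integration gives the following form of part 3:
\begin{equation}\label{pack}
\sum_{J\in\cJ,\,J\subset L}|J|\lesssim\kappa^{-2}|L| .
\end{equation}

For $J\in\cJ$, consider the image under $u$ of Lebesgue measure on $X\cap J$. By
the ham sandwich theorem, two crossing lines divide it into four equal parts. Any
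line misses the interior of one of the four. Repeating this $n$ times inside each
part, we get $4^n$ convex polygons of equal mass, and any line meets the
interiors of at most $3^n$. Take the least $n$ with $(3/4)^n\le\kappa^4$ and
triangulate. This gives $O(n4^n)=O(\kappa^{-20})$ triangles. Those whose
interiors meet a given line have total mass at most $\kappa^4|J|$.

It remains to prove part 4. If $I_E=I_0$, take $U_E=H$. Otherwise fix a smooth
even $\phi$ supported in $[-1,1]$ and equal to $1$ near $0$. With
$s=\xi+\eta\cdot u(x)$ and $r=|I_E|$, write
\[
\sgn s=(\sgn s)(1-\phi(\kappa rs))+m_x(\eta)\phi(\kappa rs)
+(\sgn s-m_x(\eta))\phi(\kappa rs).
\]
Let $U_E$ and $V_E$ have symbols $(\sgn s)(1-\phi(\kappa rs))$ and
$\phi(\kappa rs)$. Each of these symbols $k$ satisfies
$k(s)=\frac12\int\sgn(s-s')k'(s')\,ds'$, so $U_E$ and $V_E$ have the stated form.
Their kernels along the line are $O(\kappa r/t^2)$. Replacing $f$ by
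$\one_{3I_E}f$ therefore changes the slice at $x\in E$ by $O(\kappa M[f](x))$ in
norm.

The third term is bounded on $L^q(\R;L^2)$ for $1<q<\infty$ by the Carleson--Hunt
theorem. By interpolation and Plancherel's theorem, it suffices to bound it by
$\kappa^{1/6}$ on $L^2(\R)$ for each fixed $\eta\in\Xi$. We treat $s>0$, the
other half being symmetric. Let $X'$ be the set where $r(x)<|I_0|$ and
$m_x(\eta)\ne1$, and let
\[
\omega(x)=\{\xi:0\le\xi+\eta\cdot u(x)\le1/(\kappa r(x))\}.
\]
The term in question is dominated by the operator of Claim \ref{tent}, with
$A=1/\kappa$. We must verify \eqref{tentcond} with $\sigma\lesssim\kappa^2$, and
may assume $L\subset I_0$. The points $x\in E$ counted there have $I_E\subset L$
and are of three kinds.

First suppose that $I_E$ lies in no member of $\cJ$ contained in $L$. Then
$\Theta(I_E)\le\Theta(J)+\kappa^2$, where $J$ is the smallest member of $\cJ$
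containing $L$. So the sum of $|E||I_E|^{-1}\one_{I_E}$ over these $E$ is at most
$\kappa^2$, and their total measure is at most $\kappa^2|L|$.

Next suppose that $I_E$ is a maximal member $J$ of $\cJ$ in $L$. Then
$\eta\cdot u(x)$ lies in a fixed interval of length $1/(\kappa|J|)$. Part 2,
applied to the parent of $J$, bounds the measure of these points by
$C\kappa^{29}|J|$. Such intervals $J$ are disjoint.

Finally suppose that $J(x)=J\subset L$. The points for which the line
$\{v:\xi+\eta\cdot v=0\}$ meets the interior of $\Delta(x)$ have measure at most
$\kappa^4|J|$. For almost every other point, $\xi+\eta\cdot v\ge0$ on
$\Delta(x)$, and hence $\eta\cdot\Delta_x\subset[-1,\infty)$. Since
$m_x(\eta)\ne1$, \eqref{sign} forces $r(x)|\eta\cdot\Delta(x)|\le20/\kappa$. By
part 2 these points have measure $O(\kappa^{29}|J|)$ for each triangle, and so
$O(\kappa^9|J|)$ in all. By \eqref{pack}, the sum over $J$ is $O(\kappa^2|L|)$.
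This proves the lemma.

\section{Proof of Lemmas \ref{typical} and \ref{maximal}}\label{maxproof}

\subsection{Proof of Lemma \ref{typical}}

Choose $O(1/\beta)$ points $\theta_k\in\Pi$ so that every interval of mass
greater than $\beta$ for the distribution of $u\cdot e$ on $I$ contains some
$\theta_k\cdot e$. For $x$ as in the lemma there is then a $k$ with
\[
|(u(x)-\theta_k)\cdot e|\le D/|I|,\qquad
|(u(x)-\theta_k)\cdot e^\perp|\le\tau/|I| .
\]
It follows that $u(x)+Z_n$ is contained in
\[
Z_{k,n}=\{v:2^{-n-2}\le d(v-\theta_k,e)\le2^{-n+4}\}.
\]
These sets do not depend on $x$, and for fixed $k$ they have bounded overlap. Now
$\#B$ is at most the number of pairs $(k,n)$ with
$M(\one_{I\cap u^{-1}(Z_{k,n})})(x)\ge\beta$. By the weak type $(1,1)$ inequality
this number has integral $O(\beta^{-2}|I|)$. Chebyshev's inequality finishes the
proof.

\subsection{Two properties of good flags}

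Fix $x$. A prime on $I,e,\tau,\Lambda,D,B$ refers to a second flag.

\begin{claim}\label{list}
For each $\mu>0$ there is a nonempty set $W_\mu$ of $O(1/\beta)$ directions such
that every good flag with $\mu\le\min(\Lambda,4D)$ has
$\mu\,d(e,W_\mu)\le9\tau$.
\end{claim}

\begin{proof}
If the flag is as stated, then $J=I$ satisfies
$\nu_J^x\{|w|\le\mu/(8|J|)\}\le\beta$. Since $u$ is bounded, there is a smallest
dyadic $J\ni x$ with this property. It depends only on $\mu$. Let $W_\mu$ meet
every closed arc of directions whose cone has $\nu_J^x$-measure at least $\beta$.
By (a), a set of measure at least $\beta$ consists of points $w\in Y$ with
$|w|>\mu/(8|I|)$. These satisfy $d(w,e)\le9\tau/\mu$.
\end{proof}

\begin{claim}\label{angle}
Suppose that two good flags satisfy $I'\subset I$, and that $4D<\mu\le\Lambda'$
and $\mu\,d(e,e')\ge10(\tau+\tau')$. If $2^{-n}\le d(e,e')\le2^{-n+1}$, then
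$n\in B$.
\end{claim}

\begin{proof}
The points $w$ in condition (b) for the second flag satisfy $|w|\ge\mu/|I|$ and
$d(w,e')\le2\tau'/\Lambda'\le d(e,e')/5$. Hence they belong to $Z_n$.
\end{proof}

\subsection{Proof of Lemma \ref{maximal}}

Put $L=\beta^{-3}$. For a positive quadratic form $q(\eta)$, let $\Gamma_q$ be the
multiplier $e^{-q}$. To a plate $K$ we attach the form
$q=\lambda^2(\eta\cdot e)^2+\tau^2|\eta|^2$. Then
$\chi_K*|g|\lesssim\sum_{i\ge0}4^{-i}\Gamma_{4^iq}|g|$. Also
$\chi_K\le\beta^{-2}\chi_{K'}$ when $K\subset K'\subset\beta^{-1}K$, and discs are
handled by the Hardy--Littlewood theorem. So take finitely many plates, each with
a good flag, and let $N$ be the $L^2$ norm of $g\mapsto\sup\Gamma_q|g|$. By
scaling, $N$ is unchanged if all the forms are multiplied by one constant. It
suffices to show that $N\lesssim L^2$.

By linearization and duality,
\begin{equation}\label{TT}
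N^2\le2\sup\sum_{\lambda\ge\lambda'}\av{\Gamma_qg_K,\Gamma_{q'}g_{K'}},
\end{equation}
where the supremum is over nonnegative $g_K$ with disjoint supports and
$\sum\|g_K\|_2^2=1$. All pairs $(K,K')$ below have $\lambda\ge\lambda'$.
Comparing Gaussian kernels, we see that
\begin{equation}\label{swap}
q+q'\sim q+\tilde q\quad\Longrightarrow\quad
\av{\Gamma_qg_K,\Gamma_{q'}g_{K'}}\lesssim
\av{\Gamma_{Cq}g_K,\Gamma_{C\tilde q}\,g_{K'}} .
\end{equation}
The triangle inequality for $d$, applied to $e$, $e'$, and $\eta^\perp$, gives
\begin{equation}\label{shape}
q+q'\sim q+(\tau'+\lambda'd(e,e'))^2|\eta|^2 .
\end{equation}

Call a pair \emph{easy} if $q+q'\sim q+(\tau'+s)^2|\eta|^2$ for some $s$ in
\[
\{0\}\cup\{\lambda'd(w,e'):w\in W_{\lambda'}\}\cup\{\lambda'2^{-n}:n\in B'\}.
\]
This set depends only on $K'$ and has $O(L)$ elements. By \eqref{swap} and $O(L)$
applications of the Hardy--Littlewood theorem, the easy pairs contribute $O(NL)$
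to \eqref{TT}. In particular, a family in which all pairs are easy has
$N\lesssim L$. By \eqref{shape}, a pair is easy whenever
\begin{equation}\label{easy}
\lambda'\min\bigl(d(e,e'),\,d(e,W_{\lambda'})\bigr)\lesssim\tau+\tau' .
\end{equation}

By Claim \ref{list}, all pairs among the plates with $\lambda\le4D$ are easy. We
may remove these plates and assume that $\lambda>4D$ for every plate. Call a pair
\emph{hard} if
\[
I'\subset I,\qquad\lambda'd(e,e')\ge20(\tau+\tau'),\qquad
\lambda'd(e,W_{\lambda'})\ge10\tau .
\]
Every other pair is easy. This follows from \eqref{easy} if one of the two
inequalities fails. If both hold and $I\subsetneq I'$, it follows from
\eqref{shape} and Claim \ref{angle}, with $\mu=\lambda'$ and the two flags
interchanged.

To treat the hard pairs we thicken the plates. For $n\ge0$, let $t_n(K)$ be the
maximum of $\tau$ and the numbers
\[
\lambda'\min\bigl(d(e,e'),\,d(e,W_{\lambda'})\bigr),\qquad
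(K,K')\text{ hard},\quad d(e,e')\le2^{-n}.
\]
Let $q^{(n)}$ be the form $q$ with $\tau$ replaced by $t_n(K)$. Consider the
plates with direction in a set $\omega$ of diameter at most $2^{-n}$. Under this
thickening easy pairs stay easy, and hard pairs become easy by \eqref{easy}. So
the family $\{q^{(n)}:e\in\omega\}$ has maximal norm $O(L)$.

Now fix a hard pair $(K,K')$ and put $\alpha=d(e,e')$. Let $n\ge0$ be the least
integer with $t_n(K')\le100\lambda'\alpha$. It exists because $t_n(K')=\tau'$ for
large $n$. By \eqref{shape},
\begin{equation}\label{thick}
q+q'\sim q+(q')^{(n)} .
\end{equation}
Suppose $n\ge1$. By minimality there is a hard pair $(K',K'')$ with
\[
2^{-n}<d(e',e'')\le2^{-n+1},\qquad
\lambda''\min\bigl(d(e',e''),\,d(e',W_{\lambda''})\bigr)>100\lambda'\alpha .
\]
Since $\lambda''\le\lambda'$, we get $\alpha<d(e',e'')/100\le2^{-n}/50$. Claim
\ref{list} gives $\lambda''>4D'$, and then Claim \ref{angle} gives $n\in B'$.
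Moreover
\begin{gather*}
\lambda''d(e,W_{\lambda''})\ge99\lambda'\alpha>9\tau,\\
\lambda''d(e,e'')\ge0.99\,\lambda''d(e',e'')\ge10(\tau+\tau'').
\end{gather*}
So the same two claims apply to $K$ and $K''$, and show that $n$ is within $1$ of
an element of $B$.

Say that $n$ is \emph{relevant} for $K$ if $n=0$ or $\dist(n,B)\le1$. For each
$n\ge1$, cover the directions by boundedly overlapping arcs $\omega$ of diameter
at most $2^{-n}$, so that any two directions at distance at most $2^{-n}/50$ lie
in a common arc. For $n=0$ use the set of all directions. Let $\cK_{n,\omega}$
consist of the plates with $e\in\omega$ for which $n$ is relevant. Each plate
belongs to $O(L)$ of these families. We have shown that each hard pair lies in a
family $\cK_{n,\omega}$ for which \eqref{thick} holds. By \eqref{swap}, the hard
pairs contribute at most
\begin{align*}
C\sum_{n,\omega}\Bigl\langle\sum_{K\in\cK_{n,\omega}}\Gamma_{Cq}g_K,
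\sum_{K\in\cK_{n,\omega}}\Gamma_{Cq^{(n)}}g_K\Bigr\rangle
&\lesssim NL\sum_{n,\omega}\sum_{K\in\cK_{n,\omega}}\|g_K\|_2^2\\
&\lesssim NL^2 .
\end{align*}
Thus $N^2\lesssim NL^2$, which proves the lemma.

\section{Proof of Lemmas \ref{global}, \ref{LP}, and \ref{cover}}\label{restproof}

\subsection{Proof of Lemma \ref{global}}

Put $h=bf$ and $\Phi=\cC h+(M([h]^{3/2}))^{2/3}$, so that
$\|\Phi\|_2\lesssim\|f\|_2$. Given $t>0$, let $U=\{M\Phi>c_0t\}$ with $c_0$
small. Take a Whitney decomposition of $U$ into dyadic intervals $J$ such that the
intervals $3J$ have bounded overlap. Outside $U$ we have $[Tf]\le t$ almost
everywhere. For $x\in J$, \eqref{reg} and \eqref{CH} with $q=3/2$ give
\[
\cC(\one_{(3J)^c}h)(x)\lesssim\av{\cC h+\cC(\one_{3J}h)+M[h]}_J
\lesssim\av\Phi_J\lesssim c_0t .
\]
So $[Tf]\le t/2+[T(\one_{3J}f)]$ on $J$, and
\[
|\{[Tf]>t\}|\lesssim\frac\sigma t\sum_J|J|^{1/2}\|\one_{3J}f\|_2
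\lesssim\frac\sigma t|U|^{1/2}\|f\|_2\lesssim\frac\sigma{t^2}\|f\|_2^2 .
\]
Interpolation with \eqref{CH} gives the bound $\sigma^c$ on $L^q(\R;L^2)$ for an
exponent $q$ on each side of $2$, and hence for $q=2$. The scalar case is
identical.

\subsection{Proof of Lemma \ref{LP}}

We have $\av{Tf,g}=\sum_\lambda\av{TQ_\lambda(Q_\lambda f),Q_\lambda g}$. By
Cauchy--Schwarz it suffices to prove, on each slice and for $g$ supported in
$G\subset\R^2$, that
\[
\sum_\lambda\int|Q_\lambda g|^2(\rho_{K_\lambda}^G)^{-1/2}\lesssim\|g\|_2^2 .
\]
For the term $\lambda=\Lambda$ use
$|Q_\Lambda g|^2\lesssim\rho^G_{K_\Lambda}\,(\chi_{K_\Lambda}*|g|^2)$.

For the others, let $g_t$ and $\varrho_t$ be the convolutions of $g$ and $\one_G$
with the Gaussian of covariance $\tau^2\mathrm{Id}+t\,e\otimes e$. The second
derivative of $|g|^2\varrho^{-1/2}$ in the direction $(\dot g,\dot\varrho)$ is at
least $\frac23|\dot g|^2\varrho^{-1/2}$. Differentiating
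$\int|g_t|^2\varrho_t^{-1/2}$ in $t$ therefore gives
\[
\int_0^\infty\!\!\int|\partial_eg_t|^2\varrho_t^{-1/2}\,dy\,dt
\le3\int|g_0|^2\varrho_0^{-1/2}\le3\|g\|_2^2 .
\]
To justify the integration by parts, add a positive constant to $\varrho_t$ and
let it tend to zero. For $\lambda<\Lambda$ and $\lambda^2\le t\le2\lambda^2$, we
can write $Q_\lambda g=\lambda S\partial_eg_t$ with $S$ adapted to $K_\lambda$.
Also $\varrho_t\lesssim\rho^G_{K_\lambda}$. By \eqref{slow},
\[
\int|Q_\lambda g|^2(\rho^G_{K_\lambda})^{-1/2}\lesssim
\lambda^2\int|\partial_eg_t|^2\varrho_t^{-1/2}.
\]
Average in $t$ and sum in $\lambda$.

\subsection{Proof of Lemma \ref{cover}}

The tubes satisfying the hypothesis have bounded length. Go through the lengths
in decreasing order. At each length, keep selecting tubes $R$ for which the part
$N_R$ not covered by earlier selections has $|N_R|>\gamma|R|$. We will show that
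$\sum|N_R|\lesssim\gamma^{-3}|G|$ for any finite selection. The process then stops
at each length, and the union of the selected tubes is the required set.

For a selected $R$, with its interval $I$ and set $E$, define
\[
h_R(x,y)=\frac{\one_E(x)}{|I|}\int_{3I}\one_{N_R}(x',y+(x'-x)u(x))\,dx' .
\]
Then $0\le h_R\le3$ and $\int h_R\ge\gamma|N_R|$. The function $h_R$ vanishes
unless $x\in E$ and $y\in\ell(x)+3K$, so it is supported in $G$. The line of slope
$u(x)$ through such a point stays, over $3I$, in the tube $R^*$ with cross section
$5K$. If $R'$ is $R$ or a later tube, then $I'\subset I$ or
$I'\cap I=\emptyset$. Hence $\int h_Rh_{R'}\le3|N_{R'}\cap R^*|$. The sets
$N_{R'}$ are disjoint, so
\[
\int\Bigl(\sum h_R\Bigr)^2\lesssim\sum|R^*|\lesssim\gamma^{-1}\sum|N_R| .
\]
By Cauchy--Schwarz,
$\gamma\sum|N_R|\lesssim|G|^{1/2}(\gamma^{-1}\sum|N_R|)^{1/2}$, as required.

\section{Proof of Theorem \ref{annulus}}\label{annproof}

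Here we use the theorem of Bateman and Thiele \cite{BT}: for measurable
$u\colon\R\to\R$, the planar analogue of $H$ is bounded on $L^q(\R^2)$ for
$3/2<q<\infty$, uniformly in $u$. As in the work of Katz \cite{K}, exponential
integrability will make the number of lines almost irrelevant.

We may assume $p\ne2$. Choose $q\in(3/2,\infty)$ so that $p$ lies strictly between
$2$ and $q$. For a line $\Pi$ let $\cC_\Pi f=\sup_{v\in\Pi}[H_vf]_q$. After
linearization, a shear, and a rotation, the planar theorem gives
$\|\cC_\Pi f\|_q\lesssim\|f\|_q$. Put $\Phi=(M([f]_q^q))^{1/q}$. We claim that for
dyadic $I$ and every $k<\infty$,
\begin{equation}\label{moments}
\int_I\bigl(\cC_\Pi(\one_{3I}f)/\Phi\bigr)^k\lesssim_k|I| .
\end{equation}

We follow the recursion of Lerner \cite{Le}. Let $a=\av{[f]_q^q}_{3I}^{1/q}$. The
set $U\subset I$ where $\cC_\Pi(\one_{3I}f)+(M(\one_{3I}[f]_q^q))^{1/q}>Ca$ has
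measure at most $|I|/8$. Let $J$ run over the maximal dyadic intervals in which
$U$ has density greater than $1/4$. Then $\sum|J|\le|I|/2$ and
$|J\setminus U|\ge|J|/2$. So some point of $J\setminus U$ has
$\cC_\Pi(\one_{3J}f)\lesssim a$. By \eqref{reg},
$\cC_\Pi(\one_{3I\setminus3J}f)\lesssim a$ on all of $J$. Thus
\[
\cC_\Pi(\one_{3I}f)\le C\Phi+\sum_J\one_J\,\cC_\Pi(\one_{3J}f)
\quad\text{a.e. on }I,
\]
and iteration gives \eqref{moments}.

Fix $I_0$, and let $f$ be supported in $3I_0\times\R^2$. For small
$\kappa\in2^{\mathbb Z}$, take the sets $E$ and multipliers $m_x$ of Section
\ref{propproof}, and put
\[
T_\kappa f=\sum_E\one_E(U_E+m_xV_E)(\one_{3I_E}P_\tau f).
\]
The multipliers $\psi(\eta\cdot z)$ are bounded on $L^q(\R^2)$ uniformly in $z$.
For $x\in E$, replace $u(x)$ by the nearest point of $\Pi_E$. By the mean value
theorem,
\[
[H(\one_{3I_E}P_\tau f)]_q\lesssim\Phi+\cC_{\Pi_E}(\one_{3I_E}f)\quad\text{on }E .
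\]
Modulation in $x$ does not change $\Phi$. So \eqref{moments} and Minkowski's
inequality give $\int_E([T_\kappa f]_q/\Phi)^k\lesssim_k|I_E|$. Sum over $E$, and
apply the inequalities of H\"older and Kolmogorov. For large $k$ we get
\[
\av{[T_\kappa f]_q}_{I_0}\lesssim_k\kappa^{-30/k}\av{[f]_q^q}_{3I_0}^{1/q}.
\]
On the other hand, part 4 of Lemma \ref{stop} gives
\[
\av{[(HP_\tau-T_\kappa)f]}_{I_0}\lesssim\kappa^c\av{[f]^{3/2}}_{3I_0}^{2/3}.
\]
Interpolate these mixed norm bounds for $T_\kappa-T_{\kappa/2}$. If $k$ is large,
the result is summable in $\kappa$. Hence for some $s<p$,
\[
\av{[HP_\tau(\one_{3I_0}f)]_p}_{I_0}\lesssim\av{[f]_p^s}_{3I_0}^{1/s}.
\]

Since $u$ is arbitrary, we may replace $[HP_\tau\,\cdot\,]_p$ here by
$\mathcal T=\max_v[H_vP_\tau\,\cdot\,]_p$, the maximum being over any finite set
of slopes. Together with \eqref{reg}, this bounds the dyadic sharp maximal
function of $\mathcal Tf$ by $C(M([f]_p^s))^{1/s}$. The Fefferman--Stein
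inequality gives $\|\mathcal Tf\|_p\lesssim\|f\|_p$, independently of the finite
set. Letting that set increase to $\mathbb Q^2$ proves Theorem \ref{annulus}.

\end{document}
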